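\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\av}{\mathsf{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Br}{Br}

\newtheorem{theorem}{Theorem}[section]
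\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On Integral Representations of Quadratics by Norm Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Norm forms, quadratic polynomials, strong approximation, Brauer--Manin obstruction, Weyl sums.}

\begin{abstract}
The rational solutions of an equation between a quadratic polynomial and a norm form are governed by the Brauer--Manin obstruction, by work of Browning and Heath-Brown and of Derenthal, Smeets and Wei. For integral solutions the same was known when the norm comes from a quadratic field, or from a quartic field containing the roots of the polynomial. We prove it for every irreducible quadratic over $\bQ$ and every number field, subject only to the necessary condition at the real place.
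\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K$ and an irreducible polynomial $f\in\bQ[t]$ of degree two. The representations of values of $f$ by the norm form of $K$ are the points of the smooth affine variety
\begin{equation}\label{eq:X}
\cX:\quad f(t)=N_{K/\bQ}(z).
\end{equation}
Browning and Heath-Brown \cite{BHB} proved the Hasse principle and weak approximation for $\cX$ when $K$ is quartic and contains a root of $f$. Derenthal, Smeets and Wei \cite[Theorem 2]{DSW} combined that work with descent and showed, for every $K$, that the Brauer--Manin obstruction accounts for all failures of these two properties on a smooth proper model.

Integral points are less well understood. One expects \emph{strong approximation with Brauer--Manin obstruction off infinity}, which means that
\begin{equation}\label{eq:SA}
\cX(\bQ)\ \text{ is dense in the image of }\ \cX(\bA_\bQ)^{\Br(\cX)}\ \text{ in }\ \cX(\bA_\bQ^{\rm fin}),
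\end{equation}
provided that $t$ is unbounded on $\cX(\bR)$. When $[K:\bQ]=2$, the variety is an affine quadric and \eqref{eq:SA} is due to Colliot-Th\'el\`ene and Xu \cite{CTX}. In higher degree the fibration method of Colliot-Th\'el\`ene and Harari \cite{CTH} does not apply, since the fibres over the roots of $f$ need not be split and the smooth fibres have infinite Brauer groups modulo constants. Derenthal and Wei \cite[Theorem 1.1]{DW} established \eqref{eq:SA} when $K$ is quartic and contains a root of $f$; in that case the universal torsors are fibred in quadrics. They asked whether such a statement holds for all equations between a polynomial and a norm form \cite[Question 1.3]{DW}. For quadratic $K$ and polynomials of larger degree, there are results of Gundlach \cite{Gu} and Mitankin \cite{Mi} which assume Schinzel's hypothesis.

Our aim is to remove every restriction on $K$.

\begin{theorem}\label{thm:main}
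Let $f\in\bQ[t]$ be an irreducible quadratic and let $K$ be a number field. Suppose that $K$ has a real place or that the leading coefficient of $f$ is positive. Then \eqref{eq:SA} holds.
\end{theorem}

\begin{remark}
In particular, \eqref{eq:X} is soluble in $\bZ\times\cO_K$ as soon as some integral adelic point is orthogonal to the Brauer group. In the excluded case $\cX(\bR)$ is compact and \cite[Question 1.3]{DW} is vacuous. That question therefore has an affirmative answer for all irreducible quadratics in one variable over $\bQ$. We do not treat other polynomials or other ground fields, and we do not obtain an asymptotic formula for the number of solutions.
\end{remark}

Theorem \ref{thm:main} rests on a statement about the prime factors of quadratic integers. Call an element of a quadratic field \emph{positive} if it is nonzero and is positive at each real place. For $v=v_1+v_2\alpha\in\bZ[\alpha]$ put $\im(v)=v_2$, and call $v$ \emph{primitive} if $\gcd(v_1,v_2)=1$.

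\begin{theorem}\label{thm:analytic}
Let $\alpha$ be an algebraic integer of degree two, $E_0$ a number field, and $m_0$ a positive integer. There is a multiple $m$ of $m_0$ with the following property. If $\beta\in\bZ[\alpha]$ is positive and primitive and $\im(\beta)\equiv1\pmod m$, then for infinitely many positive integers $t$ one has
$$t+\alpha=\beta\,\pi_1\pi_2\cdots\pi_u,$$
where each $\pi_i\in1+m\bZ[\alpha]$ is positive and its norm is a prime that splits completely in $E_0$.
\end{theorem}

\begin{corollary}\label{cor:split}
Let $f\in\bZ[t]$ be an irreducible quadratic with positive leading coefficient, let $t_0\in\bZ$ satisfy $f(t_0)>0$, and let $E_0$ be a number field. For infinitely many integers $t$, the quotient $f(t)/f(t_0)$ is a product of primes that split completely in $E_0$. In particular, $t^2+1$ is infinitely often such a product.
\end{corollary}

To prove Theorem \ref{thm:analytic} we write $t+\alpha=\beta\bar zw$, which amounts to the equation $\det(z,\beta w)=1$, and multiply both vectors by a long product of small primes. Dilation by small primes was used for correlations of multiplicative functions by Tao \cite{Tao}, and the resulting graphs were studied through their traces by Helfgott and Radziwi\l\l{} \cite{HR} and by Pilatte \cite{Pi}. Several devices that we employ are due to OpenAI \cite{O1,O2}, in work on shifted primes: the long lists of auxiliary primes, the determinant graph on primitive vectors, its model by random lines, and a separation condition on the vertices. Complete lists of prime divisors also appear in Walsh \cite{Wa}.

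Here the dilations are by primes of a quadratic field, and we bound the graph in a different way. An alternating sum of kernels supplies the saving, while the Efron--Stein inequality replaces the analysis of primes that recur along a walk. Everything that we need about these graphs is proved below.

Section \ref{sec:prelim} gathers background on quadratic orders, Hecke $L$-functions and Weyl sums. The proofs occupy Section \ref{sec:analysis}. We introduce the dilated bilinear forms in Section \ref{sub:forms}, evaluate their averaged versions in Section \ref{sub:averaged}, and compare the two in Sections \ref{sub:model} and \ref{sub:cells}. Section \ref{sub:descent} carries out the descent, and Section \ref{sub:aux} proves three deferred lemmas.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ideals and angles in a quadratic order}\label{sub:order}

Let $\alpha,E_0,m_0$ be as in Theorem \ref{thm:analytic}. Put $F=\bQ(\alpha)$, $\cO=\bZ[\alpha]$, $\Delta=(\alpha-\bar\alpha)^2$ and $N=N_{F/\bQ}$. We identify $\cO$ with $\bZ^2$ through the basis $1,\alpha$, so that
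$$\det(x,y)=\im(\bar xy),\qquad \det(vx,vy)=Nv\,\det(x,y).$$

Enlarge $E_0$ so that it is Galois over $\bQ$ and contains $F$. Choose $m$ divisible by $4m_0\Delta$, by the primes ramified in $E_0$, and by the finite conductor of the maximal abelian subextension of $E_0/F$. Let $\Gamma$ be the set of positive elements of $1+m\cO$, and let $\fG$ be the group of fractional ideals of $F$ generated by the $(z)$ with $z\in\Gamma$. This group lies between the narrow rays modulo $m^2$ and modulo $m$, and each integral ideal in it has a generator in $\Gamma$.

Let $F_m$ be the class field of $\fG$ and put $E=E_0F_m$. Then $E/\bQ$ is Galois and unramified at the primes not dividing $m$. Since $F_m$ contains the maximal abelian subextension of $E_0/F$, it is the maximal abelian subextension of $E/F$. We call a prime $p\nmid m$ \emph{split} if it splits completely in $E$. Both ideals of $F$ above a split prime have generators in $\Gamma$. Fix a power $m_1$ of $m$ such that the maximal abelian subfield of $E$ lies in the $m_1$-th cyclotomic field.

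The group $U=\Gamma\cap\cO^\times$ is trivial if $\Delta<0$ and infinite cyclic if $\Delta>0$. By a \emph{class} we mean a positive element of $\cO$ modulo $U$. Define the angle $\theta(v)=\arg v$ if $\Delta<0$ and $\theta(v)=\frac12\log(v/\bar v)$ if $\Delta>0$. For a suitable embedding of $F$,
\begin{equation}\label{eq:polar}
\im(v)=2|\Delta|^{-1/2}\sqrt{Nv}\,\sin\theta(v),
\end{equation}
with $\sinh$ in place of $\sin$ when $\Delta>0$. The angle of a class lies in $\bT=\bR/\ell\bZ$, where $\ell=2\pi$ if $\Delta<0$ and $\theta(U)=\ell\bZ$ if $\Delta>0$.

If two classes $x,y$ have angles within $\ell/4$ of each other, we compute $\bar xy$ and $\det(x,y)$ from representatives with the same property. For other pairs of classes we set $\det(x,y)=0$. A representative $x$ of bounded angle has Euclidean length $|x|\asymp\sqrt{Nx}$. Two facts will be used often.
\begin{itemize}
\item[(S)] Distinct primitive classes of norm at most $Y$ have angles $\gg1/Y$ apart. This follows from \eqref{eq:polar}.
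\item[(D)] For a primitive class $x$ and $d\ne0$, there are $O(1)$ classes $y$ with $Ny\ll Nx$ and $\det(x,y)=d$. Indeed, their representatives differ by integer multiples of $x$.
\end{itemize}

\subsection{Hecke $L$-functions}

The subconvexity theorem of Michel and Venkatesh \cite[Theorem 1.1]{MV} provides $0<\delta<\frac14$ such that
\begin{equation}\label{eq:subconvex}
L(\tfrac12+i\tau,\psi)\ll(1+|k|+|\tau|)^{1/2-\delta}
\end{equation}
for every Hecke character $\psi$ of $F$ modulo $m^2$ that equals $e^{ik\theta}$ on $\fG$. We fix this $\delta$.

\begin{lemma}\label{lem:primes}
There are infinitely many positive integers $J$ for which the following statements hold with $P=\exp(J^7)$ and $X=\exp(J^{50})$.
\begin{enumerate}
\item Let $m_1\mid q$, $q\le\exp(J^{5/2})$, $\gcd(a,q)=1$, $a\equiv1\pmod{m_1}$ and $P\le y\le2P$. The number of split primes $p\le y$ with $p\equiv a\pmod q$ is $c_E\,\mathrm{Li}(y)/\varphi(q)+O(Pe^{-J^3})$, where $c_E>0$ depends only on $E$.
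\item Let $\psi$ be a unitary Hecke character of $E$ which is not a power of the norm. Suppose that its modulus has norm at most $e^{J^3}$ and that its archimedean parameters are $O(X^2)$. For $X^\delta\le y\le X$, the sum of $\psi$ over the prime ideals of norm at most $y$ is $O(ye^{-J^{12}})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Hecke $L$-functions of $E$ whose modulus has norm at most $Q$. By Coleman \cite[Theorem 2]{Co}, they have no zeros in
$$\sigma>1-c\big/\big(\log Q+(\log T)^{3/4}\big),$$
where $T\ge3$ bounds the height and the archimedean parameters, apart from real zeros of real characters. By the Landau--Page theorem (see, for example, \cite{KOPSZ}), all the primitive real characters together have at most one real zero exceeding $1-2c'/\log Q$.

If such a zero exceeds $1-c'/\log Q$, increase $Q$ until the zero equals $1-c'/\log Q$. No larger real zero can then exist. Hence there are arbitrarily large $Q$ for which the region above, with a smaller $c$, has no exceptions. Put $J=\lfloor(\log Q)^{1/3}\rfloor$.

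Both statements now follow from the explicit formula, truncated at height $\exp(J^{7/2})$ for (1) and at height $X^3$ for (2). In (1) we use Dirichlet characters composed with $N_{E/\bQ}$. Those which become trivial are the characters of the maximal abelian subfield of $E$, and they take the value $1$ at $a$.
\end{proof}

\subsection{Unimodular matrices and Weyl sums}

The next lemma is a case of \cite[Corollary 5.2]{GN}.

\begin{lemma}\label{lem:equi}
There is $c>0$ such that, uniformly in $q$, the proportion of the matrices of $\SL_2(\bZ)$ with norm at most $T$ that reduce to a given element of $\SL_2(\bZ/q\bZ)$ is $|\SL_2(\bZ/q\bZ)|^{-1}+O(T^{-c})$.
\end{lemma}

Most thin sectors can be carried into small boxes by unimodular matrices.

\begin{lemma}\label{lem:sectors}
Let $R$ be large and $Q\ge1$. Divide $\bT$ into arcs of equal length $\asymp R^{-2}$, lifted to a bounded interval. To all but $O(R^2/Q)$ of the arcs $I$ one can attach $\gamma\in\SL_2(\bZ)$ of norm $O(R)$ such that
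$$|\gamma^{-1}x|\ll Q\sqrt{Nx}/R$$
whenever $x$ is positive and $\theta(x)$ is within $O(R^{-2})$ of $I$. Each $\gamma$ is attached to $O(Q)$ arcs.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector with angle in $I$. Dirichlet's theorem gives a primitive $u$ with $|u|\ll R$ and $|\det(u,v)|\le1/R$. A given $u$ arises from $O(R/|u|)$ arcs, so there are $O(R^2/Q)$ arcs with $|u|<R/Q$. For the others, complete $u$ to $\gamma=(u,u^*)$ with $|u^*|\ll|u|$. Then $\det(u^*,v)\ll Q/R$. Since $x=|x|(v+O(R^{-2}))$, both $\det(x,u)$ and $\det(x,u^*)$ are $O(Q|x|/R)$.
\end{proof}

For primitive $x\in\bZ^2$ choose $x^*\in\bZ^2$ with $\det(x,x^*)=1$, and put $\xi(x)=\langle x^*,x\rangle/|x|^2$. This is well defined modulo $1$, and its numerator is a root of $\nu^2+1\equiv0\pmod{|x|^2}$. We bound the corresponding Weyl sum by Hooley's method \cite{Ho}.

\begin{lemma}\label{lem:Weyl}
Let $h\neq0$ be an integer. The sum of $e(h\xi(x))$ over the primitive $x\in[-T,T]^2$ that lie in a given sublattice of index $q$ is $\ll_\epsilon(q|h|)^{O(1)}T^{3/2+\epsilon}$.
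\end{lemma}

\begin{proof}
For $x_1\ne0$ one has $\xi(x)\equiv-\overline{x_2}/x_1+x_2/(x_1|x|^2)\pmod1$, where $\overline{x_2}$ is the inverse of $x_2$ modulo $x_1$. Omitting the second term costs $O(|h|T^\epsilon)$. Now fix $x_1$, detect the sublattice by additive characters modulo $q$, and complete the sum over $x_2$. Weil's bound for Kloosterman sums gives $(q|h|)^{O(1)}T|x_1|^{-1/2+\epsilon}$. It remains to sum over $x_1$.
\end{proof}

\section{Analysis of the determinant equation}\label{sec:analysis}

\subsection{Dilated bilinear forms}\label{sub:forms}

Fix $\beta$ as in Theorem \ref{thm:analytic}, with $m$ as in Section \ref{sub:order}. Implied constants may depend on these data. Let $J$ tend to infinity through the integers of Lemma \ref{lem:primes}, keep $P$ and $X$ from that lemma, and put
$$M=J^{11},\quad n=M+J,\quad r=202,\quad H=(2P)^n,\quad R=(XP^J)^{1/2}.$$
Note that $\log H\asymp J^{18}$, so $H=X^{o(1)}$. We write $A\lle B$ for $|A|\le\exp(O(J\log J))B$.

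Let $\cP$ be the set of split primes $p\equiv1\pmod{m_1}$ with $P<p\le(1+1/J)P$. For each of them choose $\pi_p\in\Gamma$ of norm $p$. For a set or tuple $a$ of primes of $\cP$, let $p_a$ and $\pi_a$ be the corresponding products. Put
$$V=\sum_{p\in\cP}\frac1p\asymp J^{-8},\qquad\mu(p)=\frac1{pV}\ll\frac{J^8}P,\qquad e_s=\frac{V^s}{s!}.$$
Thus $\mu$ is a probability measure on $\cP$. We have $e_n\ge1/H$, and $e_s^{-1}\lle1$ for $s\le J+r$. Let $c_j$ be the law of the product of $j$ independent primes drawn from $\mu$. In particular, $c_0$ is the point mass at $1$.

\begin{definition}
A \emph{configuration} $\omega$ assigns to each $p\in\cP$ a line $\omega_p$ through the origin of $\bF_p^2$. For primitive $x\in\bZ^2$, let $[x]$ denote the line that $x$ spans modulo $p$, and let $\Lambda(x)=\{p\in\cP:\omega_p=[x]\}$. Given primitive $x,y$, put $D=\Lambda(x)\cap\Lambda(y)$, so that $p_D\mid\det(x,y)$. For $0\le j\le r$ define
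$$A_j(x,y)=\frac{e_n}{e_{M-j}\,e_{J+j}^2}\;c_j\Big(\frac{\det(x,y)}{p_D}\Big)$$
if $|\Lambda(x)|=|\Lambda(y)|=n$ and $|D|=M-j$, and $A_j(x,y)=0$ otherwise.
\end{definition}

The configuration that matters for us is $\omega^0$, in which $\omega^0_p$ is the image of $\pi_p\cO$.

Let $\cQ_1$ and $\cQ_2$ consist of the classes in $\Gamma/U$ whose norm is a split prime in $(X^\delta,2X^\delta]$ and in $(X^{1-\delta},2X^{1-\delta}]$ respectively. Put $\cQ=\cQ_1\cQ_2$ and
$$G=\sum_{z\in\cQ}\frac1{Nz}\asymp(\log X)^{-2}=J^{-100}.$$
Define $\Psi_1(x)=(Nx)^{-1/2}$ if $x=\pi_\Lambda z$ for an $n$-element set $\Lambda\subset\cP$ and some $z\in\cQ$, and $\Psi_1(x)=0$ otherwise. Put $\Psi_2(y)=\Psi_1(y/\beta)$. Both functions are supported on primitive classes, and $\|\Psi_1\|_2^2=\|\Psi_2\|_2^2\le e_nG$. Using $\omega^0$, we form
$$\cT_j=\sum_{x,y}\Psi_1(x)A_j(x,y)\Psi_2(y)\qquad(0\le j\le r).$$

In a nonzero term of $\cT_j$ we have
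\begin{equation}\label{eq:edge}
x=\pi_Dz,\qquad y=\pi_D\beta w,\qquad z\in\pi_a\cQ,\quad w\in\pi_b\cQ,
\end{equation}
where $D,a,b$ are disjoint, $|a|=|b|=J+j$, and $c_j(\det(z,\beta w))\neq0$. Hence
\begin{equation}\label{eq:close}
Nx\asymp Ny,\qquad\theta(y)-\theta(x)\ll R^{-2}.
\end{equation}
The form $\cT_0$ counts solutions of $\det(z,\beta w)=1$, and our goal is to show that it is positive.

\subsection{The averaged forms}\label{sub:averaged}

When $j\ge1$ the determinant ranges over a fairly dense set, and $\cT_j$ can be evaluated directly.

\begin{proposition}\label{prop:main-term}
There is a constant $\mathfrak S>0$ such that $\cT_j=(\mathfrak S+o(1))e_nG^2$ for each $1\le j\le r$.
\end{proposition}

Fix such a $j$ and put $s=J+j$, $B=P^j$ and $Y=XP^s=BR^2$. Let $\fm$ be the law of the class $\pi_{p_1}\cdots\pi_{p_s}z_0$. Here the factors are independent, each $p_i$ is drawn from $\mu$, and $z_0\in\cQ$ has probability $1/(G\,Nz_0)$. The measure $\fm$ lives on primitive classes of norm $\asymp Y$, and its point masses are $\lle1/Y$. Put
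$$\cN(h)=\sum_{\det(z,\beta w)=h}\fm(z)\fm(w)\sqrt{Nz\,Nw}.$$
Let $\Gamma_q\subset(\cO/q\cO)^\times$ be the image of the elements of $\Gamma$ coprime to $q$. Let $\lambda(b,q)$ be the proportion of $v\in\Gamma_q$ with $\im(\beta v)\equiv b\pmod q$.

We need two estimates, both proved in Section \ref{sub:aux}.

\begin{lemma}\label{lem:progressions}
Let $\Phi$ be smooth and supported in $[\frac12,2]$, with $\Phi^{(i)}\ll_iJ^{2i+1}$ for $i\ge0$. For $q\le\exp(J^{5/2})$ and any $b$,
$$\frac1B\sum_{h\equiv b\ (\mathrm{mod}\ q)}\cN(h)\Phi\Big(\frac hB\Big)=c_\beta\,\lambda(b,q)\int\Phi+O(e^{-J^3}),\qquad c_\beta=\frac{|\Delta|^{1/2}}{2\ell\sqrt{N\beta}}.$$
\end{lemma}

\begin{lemma}\label{lem:kernel}
Let $T\ge2$ and $1/T\le\varepsilon\le1$. Let $c$ be supported on the integers in $[1,T^2]$, with $|c|\le1$. Suppose that its sum over any arithmetic progression, finite or infinite, is at most $\varepsilon T^2$ in absolute value. If $|a_z|,|b_w|\le1$, then
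$$\sum_{z,w}a_zb_w\,c(\det(z,w))\ll\varepsilon^{1/200}T^4(\log T)^4,$$
where $z$ and $w$ run over the primitive vectors in $[-T,T]^2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:main-term}]
In the notation \eqref{eq:edge}, we have $\Psi_1(x)=p_D^{-1/2}e_sG\,\fm(z)\sqrt{Nz}$, and similarly for $\Psi_2(y)$. For fixed $a$ and $b$, the sum of $1/p_D$ is $(1+o(1))e_{M-j}$. Therefore
\begin{equation}\label{eq:reduced}
\cT_j=(1+o(1))\,e_nG^2\Big(\sum_hc_j(h)\cN(h)+o(1)\Big).
\end{equation}
The inner error comes from the pairs $(z,w)$ with a repeated or a common prime of $\cP$. A common prime must divide $h$. So for each $h$, one member of such a pair lies in a set of $\fm$-measure $\lle1/P$, and by (D) the other member has $O(1)$ possibilities. These pairs contribute $\lle1/P$.

Next we replace $c_j$ by a sifted model. Let $W$ be the density of the product of $j$ independent variables, each with density proportional to $1/(y\log y)$ on $(P,(1+1/J)P]$. It is supported in $[B,1.1B]$ and has total variation $O(J/B)$. With $Z=\exp(J^2)$, put
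$$c^\sharp(h)=W(h)\,m_1\mathbf 1_{h\equiv1\ (m_1)}\prod_{p\le Z,\ p\nmid m}\frac{\mathbf 1_{p\nmid h}}{1-1/p}.$$

We claim that $c_j-c^\sharp$ has sum $O(Z^{-1/2})$ over every arithmetic progression. Both functions are $\ll J^{O(1)}/B$, which settles the moduli exceeding $Z$. For the other moduli, we may pass to a modulus $q\le m_1Z$ that is divisible by $m_1$ and has no prime factor above $Z$. Both functions vanish on the class $b\bmod q$ unless $\gcd(b,q)=1$ and $b\equiv1\pmod{m_1}$. In that case the sum of either one over $h\le y$, $h\equiv b\pmod q$ equals
$$\frac{\varphi(m_1)}{\varphi(q)}\int_0^yW+O(1/Z).$$
For $c_j$ this follows from Lemma \ref{lem:primes}(1), applied to one prime at a time. For $c^\sharp$ it follows from the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} at level $\sqrt P$. This proves the claim.

Apply Lemma \ref{lem:sectors} with $Q=\exp(J^{3/2})$, and sort the pairs $(z,w)$ by the arc containing $\theta(z)$. By (S), each arc accounts for $O(B^2)$ pairs with $0<\det(z,\beta w)\ll B$, and each pair has weight $\lle1/(YB)$. For an arc with an attached matrix $\gamma$, the vectors $\gamma^{-1}z$ and $\gamma^{-1}(\beta w)$ have length $O(Q\sqrt B)$, so Lemma \ref{lem:kernel} applies. Altogether
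$$\sum_h(c_j-c^\sharp)(h)\cN(h)\lle Q^{-1}+Q^4Z^{-1/400},$$
and the left side is $o(1)$.

Finally, we evaluate $\sum_hc^\sharp(h)\cN(h)$. The function $BW(B\,\cdot)$ lies between two nonnegative functions $\Phi$ as in Lemma \ref{lem:progressions}, each of integral $1+o(1)$. Since $\cN\ge0$, we may apply the fundamental lemma again, now at level $\exp(J^{5/2})/m_1$.

The local densities are multiplicative. Since $\beta$ is primitive, $\im(\beta\cO)=\bZ$, and hence $\lambda(1,m_1)=m/m_1$. For $p\nmid m$ we have $\lambda(0,p)=0$ if $p\mid N\beta$, and $\lambda(0,p)=1/\big(p-(\frac\Delta p)\big)$ otherwise. The sum therefore tends to
$$\mathfrak S=c_\beta\,m\prod_{p\nmid m}\frac{1-\lambda(0,p)}{1-1/p}.$$
The product converges absolutely, and it is positive because $m$ is even. With \eqref{eq:reduced} this gives the proposition.
\end{proof}

\subsection{A random model}\label{sub:model}

We now let the configuration vary. Fix a constant $C_0\ge1$, on which implied constants may depend.

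\begin{definition}
A \emph{cell} is a finite set $\cC$ of primitive vectors whose lengths, for some inner product on $\bR^2$, have all ratios at most $C_0$. Let $x\in\cC$ and let $\Lambda\subset\cP$ have $n$ elements. The pair $(x,\Lambda)$ is \emph{regular} if the following holds for each $p\in\cP\setminus\Lambda$ and each line $l$ modulo $p$: there are at most $4^J$ sets $D\subset\Lambda$ of size $M$ for which some $y\in\cC$ has $[y]=l$ and $|\det(x,y)|=p_D$.

The matrix $\mA=\mA(\cC,\omega)$ is indexed by $\cC$. Its $(x,y)$ entry is
$$\sum_{j=0}^r(-1)^j\binom rjA_j(x,y)$$
if $(x,\Lambda(x))$ and $(y,\Lambda(y))$ are both regular, and is $0$ otherwise.
\end{definition}

As in (D), each $x\in\cC$ has $O(1)$ partners $y\in\cC$ with a given determinant. Consequently the row and column sums of $A_j$ within a cell are
\begin{equation}\label{eq:rows}
\ll\frac{e_n}{e_{M-j}\,e_{J+j}^2}\binom n{J+j}=\frac1{e_{J+j}}\lle1.
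\end{equation}

Give the set $\Omega$ of configurations the uniform measure. For $\vf:\Omega\to\bR^{\cC}$ put
$$\|\vf\|^2=\sum_x\bE\,\vf_x^2,\qquad\cI(\vf)=\sum_x\sum_{p\in\cP}\bE\Var_p\vf_x,\qquad\|\vf\|_*^2=\|\vf\|^2+2^{-J}\cI(\vf),$$
where $\Var_p$ denotes the variance in the coordinate $\omega_p$. The following lemma is the heart of the argument.

\begin{lemma}\label{lem:one-step}
For all $\vf,\vg:\Omega\to\bR^\cC$ one has $\bE\langle\vf,\mA\vg\rangle\ll J^{-r/2}\|\vf\|_*\|\vg\|_*$.
\end{lemma}

\begin{proof}
\emph{Step 1: a common probability space.} For each $p$, independently, choose a uniformly random ordering of the lines modulo $p$. Let $\mathcal H$ be the resulting real $L^2$ space. For an $n$-element set $\Lambda$, let $\omega^{x,\Lambda}_p$ be $[x]$ if $p\in\Lambda$, and the first line other than $[x]$ if $p\notin\Lambda$. Then $\omega^{x,\Lambda}$ has the law of $\omega$ conditioned on $\Lambda(x)=\Lambda$. That event has probability $\varpi/p_\Lambda$, where $\varpi=\prod_{p\in\cP}p/(p+1)\asymp1$.

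Define $u(x,\Lambda)=\vf_x(\omega^{x,\Lambda})\in\mathcal H$ for regular $(x,\Lambda)$. We view $u$ as a function on $\cC\times\cP^n$, symmetric in the primes, which vanishes on irregular pairs and on tuples with a repetition. For counting measure on $\cC$ and $\mu^n$ on $\cP^n$,
\begin{equation}\label{eq:u-norm}
\|u\|^2\ll\|\vf\|^2/e_n.
\end{equation}
Define $v$ from $\vg$ in the same way.

Fix $j$ and put $s=J+j$. Draw tuples $D,a,b$ of lengths $M-j,s,s$ from $\mu$ and an integer $h$ from $c_j$, all independently. Let $\Sigma_j$ denote the operation of summing over $x,y\in\cC$ with $\det(x,y)=p_Dh$ and then taking the expectation. Call the datum $\mathbf e=(D,a,b,h,x,y)$ \emph{proper} if the entries of $D,a,b$ are distinct, $\gcd(h,p_ap_b)=1$, and both $(x,D\cup a)$ and $(y,D\cup b)$ are regular.

We have $[x]=[y]$ modulo $p$ exactly when $p\mid p_Dh$. So for proper $\mathbf e$, the event $\{\Lambda(x)=D\cup a,\ \Lambda(y)=D\cup b\}$ has probability $\varpi^2(1+O(n/P))/(p_Dp_ap_b)$. Let $\omega_p^{\mathbf e}$ be $[x]$ on $D\cup a$, $[y]$ on $b$, and the first line outside $\{[x],[y]\}$ elsewhere. This has the law of $\omega$ conditioned on that event. Writing $u_{\mathbf e}=\vf_x(\omega^{\mathbf e})$ and $v_{\mathbf e}=\vg_y(\omega^{\mathbf e})$, we obtain
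\begin{equation}\label{eq:expanded}
\bE\langle\vf,\mA\vg\rangle=\varpi^2e_n\sum_{j=0}^r(-1)^j\binom rj\Sigma_j\Big[\mathbf 1_{\rm proper}\,(1+O(n/P))\langle u_{\mathbf e},v_{\mathbf e}\rangle\Big].
\end{equation}

\emph{Step 2: removing the conditioning at the other endpoint.} We claim that
\begin{equation}\label{eq:claim}
\Sigma_j\Big[\mathbf 1_{\rm proper}\,\|u_{\mathbf e}-u(x,D\cup a)\|^2\Big]\ll4^{-J}\,\cI(\vf)/e_n.
\end{equation}
Fix everything but $b$. Write $\Lambda=D\cup a$ and $\omega=\omega^{x,\Lambda}$, and let $\cP'$ be the set of $p\in\cP\setminus\Lambda$ with $p\nmid h$. For $p\notin\Lambda$ and a line $l\ne[x]$ put
$$I(p,l)=\frac1p\,\bE\,\big|\vf_x(\omega^{p\to l})-\vf_x(\omega)\big|^2,$$
where $\omega^{p\to l}$ is obtained by changing $\omega_p$ to $l$.

The random set $\mathbf b=\{p\in\cP':\omega_p=[y]\}$ contains each $p\in\cP'$ independently with probability $1/p$. It is independent of the family $\omega'$ of first lines outside $\{[x],[y]\}$. There is a single function $\Xi$ such that $u(x,\Lambda)=\Xi(\omega',\mathbf b)$ and $u_{\mathbf e}=\Xi(\omega',b)$. An independent copy of $\mathbf b$ equals a given set $b\subset\cP'$ with probability $\gg1/p_b$, whereas our random $s$-tuple produces that set with probability $1/(e_sp_b)$. The Efron--Stein inequality \cite{ES} therefore gives
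$$\bE_b\,\mathbf 1_{\rm proper}\|u_{\mathbf e}-u(x,\Lambda)\|^2\ll e_s^{-1}\,\bE\Var(\Xi\mid\omega')\le e_s^{-1}\sum_{p\in\cP'}I(p,[y]).$$

Now keep $x$ and $\Lambda$ fixed, average over $D\subset\Lambda$ and $h$, and sum over $y$. Let $\eta_j$ be the largest total weight that a pair $(p,l)$ receives. If $j=0$, regularity gives $\eta_0\ll4^J/\binom nJ$. Since $MV\asymp J^3$, it follows that
$$\eta_0/e_J\ll\big(4J^2/(MV)\big)^J\ll4^{-J}.$$

If $j\ge1$, fix $D$ and all the primes of $h$ but one, say $q$, and write $p_Dh=dq$. Choose $x^*$ with $\det(x,x^*)=1$ and $[x^*]=l$. A vector $y$ with $\det(x,y)=\pm dq$ and $[y]=l$ has the form $\pm dq\,x^*+pk\,x$, and $q\nmid k$ because $y$ is primitive. Projecting $y$ orthogonally on $x$ confines $k/q$ to a fixed interval of length $O(P^{-2})$. Such an interval holds $O(1)$ reduced fractions with denominator at most $2P$. Hence $\eta_j\ll J^8/P$, and again $\eta_j/e_s\ll4^{-J}$.

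The sum $\sum_lI(p,l)$ is twice the mean variance of $\vf_x$ in $\omega_p$, conditioned on $\Lambda(x)=\Lambda$. Multiply it by the probability of that event and sum over $x$, $\Lambda$ and $p\notin\Lambda$. By the law of total variance the result is at most $2\cI(\vf)$. This proves \eqref{eq:claim}, and the same argument applies to $v$.

Given $x,D,a$, the probability that $b$ meets $a$ or that $\gcd(h,p_ap_b)>1$ is $\ll J^{O(1)}/P$. For all other improper data, $u$ or $v$ vanishes. So \eqref{eq:u-norm}, \eqref{eq:expanded}, \eqref{eq:claim} and Cauchy's inequality yield
$$\bE\langle\vf,\mA\vg\rangle=\varpi^2e_n\mathcal B+O\big(2^{-J/2}\|\vf\|_*\|\vg\|_*\big),$$
where
$$\mathcal B=\sum_{j=0}^r(-1)^j\binom rj\Sigma_j\langle u(x,D,a),v(y,D,b)\rangle.$$

\emph{Step 3: the alternating sum.} Let $\av_i$ average over the $i$-th prime and put $\nabla_i=1-\av_i$. Write $\av_I$ and $\nabla_I$ for the products over $i\in I$. Let $\tilde u$ and $\tilde v$ be the averages of $u$ and $v$ over the last $J$ primes. For functions on $\cC\times\cP^M$ consider the bilinear form
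$$\mathcal D(u',v')=\bE_{\mathbf p}\sum_{\det(x,y)=p_1\cdots p_M}\langle u'(x,\mathbf p),v'(y,\mathbf p)\rangle\ll\|u'\|\|v'\|.$$
If $I\subset\{1,\dots,r\}$ has $j$ elements, then $\Sigma_j\langle u,v\rangle=\mathcal D(\av_I\tilde u,\av_I\tilde v)$, with the primes indexed by $I$ playing the role of $h$. Since $1-\av_i\otimes\av_i=\nabla_i\otimes1+\av_i\otimes\nabla_i$, we get
$$\mathcal B=\sum_I(-1)^{|I|}\mathcal D(\av_I\tilde u,\av_I\tilde v)=\sum_I\mathcal D(\nabla_I\av_{I'}\tilde u,\nabla_{I'}\tilde v),$$
where $I'=\{1,\dots,r\}\setminus I$.

Let $S$ consist of $I$ and the last $J$ indices. As $I_1$ runs over the subsets of $S$ of size $|I|$, the functions $\nabla_{I_1}\av_{S\setminus I_1}u$ are mutually orthogonal projections of $u$. By symmetry they all have the same norm, and one of them is $\nabla_I\tilde u$. Thus
$$\|\nabla_I\tilde u\|^2\le\binom{J+|I|}{|I|}^{-1}\|u\|^2\ll J^{-|I|}\|u\|^2.$$
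The same holds for $v$ and $I'$. Hence $\mathcal B\ll J^{-r/2}\|u\|\|v\|$, and \eqref{eq:u-norm} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:moment}
Let $\cC$ be a cell with $|\cC|\le H^{13}$, and let $k=\lceil\log H\rceil$. Draw $\gamma$ uniformly from the matrices of $\SL_2(\bZ)$ with norm at most $T$, where $T\asymp R$, and put $\mA=\mA(\cC,\gamma^{-1}\omega^0)$. Then the mean of $\operatorname{tr}(\mA^{\sf T}\mA)^k$ is at most $(CJ^{-r/2})^{2k}$ for a constant $C$.
\end{proposition}

\begin{proof}
We first take $\omega$ uniform on $\Omega$. Let $\vf^{(0)}$ be the constant basis vector at $x_0\in\cC$. Obtain $\vf^{(1)},\dots,\vf^{(2k)}$ by applying $\mA$ and $\mA^{\sf T}$ alternately.

Each entry of $\vf^{(i)}$ is a linear combination of indicators of events
$$\{\Lambda(x_t)=\Lambda_t\ \text{ for }0\le t\le i\},\qquad|\Lambda_t|=n,$$
and the absolute values of the coefficients sum to $H^{O(k)}$. A nonempty event of this kind prescribes $\omega_p$ for $p\in\bigcup\Lambda_t$ and requires $\nu=0$, where $\nu$ counts the other primes with $\omega_p\in\{[x_0],\dots,[x_i]\}$. Put $d=J^{38}$. Then
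\begin{equation}\label{eq:Bonferroni}
\Big|\mathbf 1_{\nu=0}-\sum_{l<d}(-1)^l\binom\nu l\Big|\le\binom\nu d,\qquad\bE\binom\nu d^2\le2^{-d}\,\bE\,8^\nu\le2^{-d}e^{O(k)}.
\end{equation}

We have $k\log H\asymp J^{36}$ and $(2k+1)n\le d$. So $\vf^{(i)}$ is within $\exp(-J^{37})$ in norm of a sum of functions that each depend on at most $2d$ coordinates. Such a sum satisfies $\cI\le2d\,\|\cdot\|^2$, while every function satisfies $\cI\le|\cP|\,\|\cdot\|^2$. Therefore $\|\vf^{(i)}\|_*\ll\|\vf^{(i)}\|+\varepsilon$ with $\varepsilon=\exp(-J^{36})$. Lemma \ref{lem:one-step} now gives
$$\|\vf^{(i+1)}\|^2\ll J^{-r/2}\big(\|\vf^{(i+1)}\|+\varepsilon\big)\big(\|\vf^{(i)}\|+\varepsilon\big).$$
Since $\varepsilon\le J^{-rk}$, induction shows that $\|\vf^{(k)}\|\le(CJ^{-r/2})^k$. The mean trace is the sum of $\|\vf^{(k)}\|^2$ over $x_0$, and the factor $|\cC|\le e^{13k}$ is absorbed by enlarging $C$.

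Now take $\omega=\gamma^{-1}\omega^0$, and apply \eqref{eq:Bonferroni} to the trace $\sum_{x_0}\vf^{(2k)}_{x_0}$. The truncated expansion and its error majorant are combinations of indicators that prescribe at most $2d$ lines. Their coefficients have total size $X^{o(1)}$, and the moduli involved are at most $(2P)^{2d}=X^{o(1)}$. A uniform element of $\SL_2(\bZ/q\bZ)$ makes the lines at the primes dividing $q$ independent and uniform. By Lemma \ref{lem:equi}, the two means of the trace differ by $O(\exp(-J^{37}))$, which is negligible.
\end{proof}

\subsection{Decomposition into cells}\label{sub:cells}

We return to $\omega^0$. Let $C_1$ be a large constant. Cut $\bT$ into equal arcs of length between $C_1R^{-2}$ and $2C_1R^{-2}$, and cut the range of $\log Nx$ into intervals of length $C_1$. If both partitions are translated at random, then by \eqref{eq:close} a pair $(x,y)$ occurring in some $\cT_j$ is separated with probability $O(1/C_1)$. By Proposition \ref{prop:main-term}, we may fix $C_1$ and the translations so that the separated pairs contribute at most $\frac12\mathfrak Se_nG^2$ to $\sum_{j\ge1}\binom rj\cT_j$.

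The primitive elements in one piece of the partition, represented with bounded angle, form a cell for the standard inner product and a suitable constant $C_0$. Only norms $O(XH)$ are relevant. The next lemma, proved in Section \ref{sub:aux}, shows that irregular vertices are rare.

\begin{lemma}\label{lem:irregular}
Let $\Lambda\subset\cP$ have $n$ elements. The number of primitive classes $x\in\pi_\Lambda\cO$ with $Nx\ll Xp_\Lambda$ for which $(x,\Lambda)$ is not regular in the cell of $x$ is $O(XP^{-1/2})$.
\end{lemma}

\begin{proposition}\label{prop:positive}
One has $\cT_0\ge(\frac12\mathfrak S+o(1))e_nG^2$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:sectors} with $Q=H^5$. If $\gamma$ is attached to the arc of a cell $\cC$, then $\gamma^{-1}\cC$ is a cell inside $[-H^6,H^6]^2$, and
$$\mA(\cC,\omega^0)=\mA(\gamma^{-1}\cC,\gamma^{-1}\omega^0).$$
Each set $\gamma^{-1}\cC$ is cut out from the primitive points of this box by four inequalities of degree at most two. Hence only $H^{O(1)}$ different sets occur.

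By Proposition \ref{prop:moment} and Markov's inequality, there is a constant $C$ with the following property. For all but a proportion $H^{-10}$ of the $O(R^2)$ matrices $\gamma$, every one of these sets $\cC'$ satisfies $\|\mA(\cC',\gamma^{-1}\omega^0)\|\le CJ^{-r/2}$. Each $\gamma$ serves $O(H^5)$ arcs. So apart from $O(R^2H^{-5})$ bad arcs, all our cells satisfy
\begin{equation}\label{eq:norm}
\|\mA(\cC,\omega^0)\|\le CJ^{-r/2}.
\end{equation}

Discard the vertices in bad arcs and the irregular vertices. By (S), an arc contains $O(XH/R^2)$ relevant classes, and $\Psi_i^2\le1/X$. The bad arcs therefore carry $\Psi_i^2$-mass $O(H^{-4})$. By Lemma \ref{lem:irregular}, the irregular vertices carry mass $O(e_nP^{-1/2})$. By \eqref{eq:rows} and Schur's test, the pairs inside a cell that have a discarded endpoint contribute $\lle e_nP^{-1/4}$ to each $\cT_j$. This is $o(e_nG^2)$.

Let $\cT_j'$ be the part of $\cT_j$ that comes from pairs of retained vertices in a common cell. By \eqref{eq:norm},
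$$\sum_{j=0}^r(-1)^j\binom rj\cT_j'\ll J^{-101}\|\Psi_1\|_2\|\Psi_2\|_2\le J^{-101}e_nG=o(e_nG^2).$$
Since $\cT_0\ge\cT_0'$ and $\sum_{j\ge1}(-1)^{j+1}\binom rj=1$, the result follows from Proposition \ref{prop:main-term}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
For large $J$ in our sequence, $\cT_0$ has a nonzero term. In the notation \eqref{eq:edge} this means $\im(\beta\bar zw)=1$, so $\beta\bar zw=t+\alpha$ with $t\in\bZ$. This element has norm $\asymp R^4$ and angle $O(R^{-2})$, so $t\to+\infty$ with $J$. Both $\bar z$ and $w$ are products of elements of $\Gamma$ whose norms are split primes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:split}]
Let $a$ be the leading coefficient of $f$, and write $af(t)=N(at+\alpha)$ with $\alpha$ an algebraic integer. The element $\beta=at_0+\alpha$ has positive norm. After changing the signs of $t$, $t_0$ and $\alpha$ if necessary, it is positive. Theorem \ref{thm:analytic} with $m_0=a$ gives infinitely many $t'$ with $t'+\alpha=\beta\pi_1\cdots\pi_u\equiv\beta\pmod{a\cO}$. Thus $a\mid t'$, and we conclude by taking norms.
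\end{proof}

\subsection{Descent}\label{sub:descent}

We first translate Theorem \ref{thm:analytic} into a statement about the torsors of $\cX$.

\begin{proposition}\label{prop:torsor}
Let $F=\bQ(\alpha)$ be a quadratic field, $L$ a nonzero \'etale $F$-algebra, and $\rho\in F^\times$. Let $\cW$ be the affine $\bQ$-variety
$$t+\alpha=\rho\,N_{L/F}(\zeta).$$
If $t$ is unbounded on $\cW(\bR)$, then $\cW(\bQ)$ is dense in $\cW(\bA_\bQ^{\rm fin})$.
\end{proposition}

\begin{proof}
Let $(t_p,\zeta_p)$ be a finite adelic point. After multiplying $t,\alpha,\rho$ by a nonzero integer, we may assume that $\alpha$ and all the $t_p$ are integral and that $t$ is unbounded above on $\cW(\bR)$. Choose a real point $(t_\infty,\zeta_\infty)$ at which $t_\infty+\alpha$ is positive at each real place of $F$.

Let $S$ be a finite set of primes outside which $\rho$ is a unit and $\zeta_p$ is integral. We must find a rational point with $\zeta$ close to $\zeta_p$ for $p\in S$ and integral elsewhere. As $\cW$ is smooth and geometrically integral, we may suppose that $\zeta_p$ is invertible for all $p$ in any given finite set. Choose $m_2$, divisible by the primes of $S$, such that $\zeta/\zeta_p\equiv1\pmod{m_2}$ at these primes is close enough.

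Let $L_1$ be a field factor of $L$, and put $d=[L_1:F]$. By Chevalley's theorem \cite{Ch}, there is a multiple $m_0$ of $m_2(\alpha-\bar\alpha)^2$ such that each unit of $F$ congruent to $1$ modulo $m_0$ is the $d$-th power of a unit congruent to $1$ modulo $m_2$. Let $E_0$ be the narrow ray class field of $L_1$ modulo $m_0$, and take $m$ from Theorem \ref{thm:analytic}.

Dirichlet's theorem for ray classes provides $\zeta_0\in L^\times$ with the following properties.
\begin{itemize}
\item It has the signs of $\zeta_\infty$, and is as close as we like to $\zeta_p$ for $p\mid m$.
\item Away from $m$, each of its components generates a prime ideal of degree one, and these ideals lie over distinct rational primes.
\end{itemize}
Then $\beta=\rho N_{L/F}(\zeta_0)$ is positive and is close to $t_p+\alpha$ for $p\mid m$. Away from $m$ it is integral, with squarefree norm. So $\beta$ is a primitive element of $\bZ[\alpha]$ with $\im(\beta)\equiv1\pmod m$.

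Theorem \ref{thm:analytic} gives $t+\alpha=\beta\pi_1\cdots\pi_u$. Each ideal $(\pi_i)$ is the norm of a prime of $L_1$ which has a generator congruent to $1$ modulo $m_0$. Hence $\pi_1\cdots\pi_u=\epsilon N_{L_1/F}(\zeta_1)$, where $\zeta_1$ is integral, $\epsilon$ is a unit, and both are $1$ modulo $m_0$. Write $\epsilon=\epsilon_1^d=N_{L_1/F}(\epsilon_1)$ with $\epsilon_1\equiv1\pmod{m_2}$. Multiplying the $L_1$-component of $\zeta_0$ by $\epsilon_1\zeta_1$ produces the required point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $f(t)=c\,N_{F/\bQ}(t+\alpha)$ and put $L=K\otimes F$. By \cite[Proposition 2]{DSW} and its proof, $\cX$ has only constant invertible functions over $\overline\bQ$, and its geometric Picard group is free of finite rank. Moreover, the restriction of any universal torsor to $\{f\ne0\}$ is an open subset of a variety $\cW$ as in Proposition \ref{prop:torsor}, with $cN_{F/\bQ}(\rho)=N_{K/\bQ}(\eta)$ for some $\eta\in K^\times$. The projection is the restriction of the morphism
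$$\cW\to\cX,\qquad(t,\zeta)\mapsto(t,\eta N_{L/K}(\zeta)).$$
In this situation the descent lemma \cite[Lemma 3.1]{DW} states that \eqref{eq:SA} holds if every such $\cW$ satisfies strong approximation off infinity.

It remains to check that $t$ is unbounded on $\cW(\bR)$. If $F$ is imaginary or $K$ has a real place, the norm $L\otimes\bR\to F\otimes\bR$ is surjective. Otherwise $c>0$ and $N_{K/\bQ}(\eta)>0$, so $N_{F/\bQ}(\rho)>0$. Then $(t+\alpha)/\rho$ is totally positive for all large $t$ of one sign.
\end{proof}

\subsection{Proofs of the deferred lemmas}\label{sub:aux}

The first proof divides the frequencies in the manner of Matom\"aki and Radziwi\l\l{} \cite{MR}.

\begin{proof}[Proof of Lemma \ref{lem:progressions}]
Let $\Theta=\bR$ if $\Delta>0$ and $\Theta=\bR/2\pi\bZ$ if $\Delta<0$. The group $\mathbb G=(\Gamma_q\times\Theta)/U$ is compact. Its characters are $\psi(z)=\chi(z)e^{ik\theta(z)}$, where $\chi$ is a character of $\Gamma_q$ and $k$ runs over a coset of $(2\pi/\ell)\bZ$ determined by $\chi$. Put
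$$\widehat\fm(\psi,\tau)=\sum_z\fm(z)\psi(z)(Nz)^{i\tau},\qquad\psi'(z)=\psi(\bar z).$$

By \eqref{eq:polar}, the sum in the lemma is the $\fm\times\fm$-mean of a function of $N(\bar zw)$ and of the image of $\bar zw$ in $\mathbb G$. This function is $O(JR^2)$ and is supported on angles in an interval of length $O(R^{-2})$. We multiply it by a smooth cutoff for $N(\bar zw)\asymp Y^2$, which does not change the mean. Fourier and Mellin inversion express the sum as
$$\sum_\psi\int_\bR\kappa(\psi,\tau)\,\widehat\fm(\psi,\tau)\,\widehat\fm(\psi',\tau)\,d\tau,\qquad\kappa(\psi,\tau)\ll_A\frac{J^{O_A(1)}}{(1+|k|/R^2+|\tau|)^A}.$$
The trivial character contributes the mean over $\mathbb G$. Whatever the value of $N(\bar zw)$, this mean is $c_\beta\lambda(b,q)\int\Phi+O(R^{-1})$, by \eqref{eq:polar}.

The range $\max(|k|,|\tau|)>X^2$ is negligible, and there are at most $q^2$ characters $\chi$. By Cauchy's inequality it is enough to prove
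\begin{equation}\label{eq:mean-square}
\sum_{k\in I,\ \psi\ne1}|\widehat\fm(\psi,\tau)|^2\ll e^{-J^4}
\end{equation}
for each $\chi$, each $|\tau|\le X^2$, and each interval $I\subset[-X^2,X^2]$ of length $R^2$.

Factor $\widehat\fm=S^sS_1S_2$, where $S,S_1,S_2$ are the transforms of our probability measures on $\{\pi_p\}$, $\cQ_1$ and $\cQ_2$. Suppose that a probability measure on primitive classes of norm at most $Y'$ has point masses at most $\eta$. By (S) and the large sieve, the squares of the absolute values of its transform over $k\in I$ sum to
\begin{equation}\label{eq:large-sieve}
\ll(R^2+Y')\eta.
\end{equation}
Applying this to $S^{s-1}S_1S_2$ shows that the $k$ with $|S|\le P^{-\delta/10}$ contribute $\lle P^{-\delta/5}$ to \eqref{eq:mean-square}.

Let $\mathcal K$ be the set of remaining $k$. Apply \eqref{eq:large-sieve} to $S^u$ with $u=J^{43}$, so that $P^u=X$. Here $Y'=X^{1+o(1)}$ and $\eta\le u!\,(\max\mu)^u=X^{-1+o(1)}$. It follows that $|\mathcal K|\le X^{\delta/5+o(1)}$.

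Put $Y_2=X^{1-\delta}$. For distinct $k,k'\in I$, consider a smoothly weighted sum of $e^{i(k-k')\theta}$ over the integral ideals of $\fG$ with norm $\asymp Y_2$. By \eqref{eq:subconvex} it is
$$\ll Y_2^{1/2}X^{1/2-\delta+o(1)}=Y_2X^{-\delta/2+o(1)}.$$
The Hal\'asz--Montgomery inequality thus gives
$$\sum_{k\in\mathcal K}|S_2|^2\ll(\log X)\big(1+|\mathcal K|X^{-\delta/2+o(1)}\big)\ll\log X.$$

Finally, up to a negligible error, $S_1$ is a weighted sum over the primes of $E$ of the Hecke character $\psi\circ N_{E/F}$ modulo $m^2q$, twisted by a power of the norm. If $k\ne0$, the infinity type shows that this character is not a power of the norm. If $k=0$ and $\psi\ne1$, it has finite order, and it is nontrivial because $F_m$ is the maximal abelian subextension of $E/F$. Lemma \ref{lem:primes}(2) gives $S_1\ll e^{-J^{11}}$, and \eqref{eq:mean-square} follows.
\end{proof}

The second proof uses the multiplicative large sieve with a determinant as the modulus, much as in Heath-Brown and Li \cite{HBL}.

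\begin{proof}[Proof of Lemma \ref{lem:kernel}]
Put $Q=\varepsilon^{-1/100}$ and $Y=T^2$. Let $\phi\ge0$ be a fixed smooth function of compact support with $\phi\ge1$ on $[-1,1]^2$. By Cauchy's inequality, the square of the sum is $\ll Y\sum_{w,w'}|S(w,w')|$, where
$$S(w,w')=\sum_{z\in\bZ^2}\phi(z/T)\,c(\det(z,w))\,\overline{c(\det(z,w'))}\ll Y.$$
It suffices to show that $\sum|S(w,w')|\ll Y^3Q^{-1}(\log T)^8$. There are $O(Y^2/Q)$ pairs with $d=|\det(w,w')|<Y/Q$, and these are acceptable.

For any other pair, $w\equiv\lambda w'\pmod d$ for a unit $\lambda$. The map $z\mapsto(h_1,h_2)=(\det(z,w),\det(z,w'))$ is a bijection from $\bZ^2$ onto the lattice $h_1\equiv\lambda h_2\pmod d$. Two pairs with the same $d$ and $\lambda$ differ by a matrix of $\mathrm{GL}_2(\bZ)$ with entries $O(Q)$, so each $(d,\lambda)$ occurs $O(Q^4)$ times. The partial derivatives of $z/T$ with respect to $h_1,h_2$ are $O(Q/Y)$, so partial summation removes $\phi$ at a cost of $O(Q^2)$. We are reduced to proving, for fixed $t_1,t_2\le Y$, that
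\begin{equation}\label{eq:BDH}
\sum_{d\le2Y}\ \sideset{}{^*}\sum_{\lambda\bmod d}\ \Big|\sum_{\substack{h_1\le t_1,\ h_2\le t_2\\h_1\equiv\lambda h_2\ (d)}}c(h_1)\overline{c(h_2)}\Big|\ll Y^3Q^{-7}(\log T)^8.
\end{equation}

Sort the terms by $g=\gcd(h_1,d)=\gcd(h_2,d)$, and write $d=gd'$. A unit modulo $d'$ has at most $g$ lifts. Trivially each $g$ contributes $O(Y^3/g^2)$, so we may assume $g\le Q^7$. Put $C_i(\chi)=\sum_{gh\le t_i}c(gh)\chi(h)$. By orthogonality and Cauchy's inequality, $g$ contributes $O(g\sqrt{Y\mathcal E})$, where
$$\mathcal E=\sum_{d'\le2Y}\ \sum_{\chi\bmod d'}|C_1(\chi)C_2(\chi)|^2.$$

Write $d'=d_1d_2$, where $d_1$ is the conductor of $\chi$. For fixed $d_2$, the large sieve \cite[Theorem 7.13]{IK} bounds the sum by $O(Y^4(\log T)^3)$. We use this for $d_2\le YQ^{-42}$. Otherwise $d_1\le2Q^{42}$. M\"obius inversion and the hypothesis on progressions then give $|C_i(\chi)|\le\tau(d_2)d_1\varepsilon Y$, so these terms total $O(Q^{252}\varepsilon^4Y^5(\log T)^{15})$. Hence $\mathcal E\ll Y^5Q^{-42}(\log T)^{15}$, and summing over $g$ gives \eqref{eq:BDH}.
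\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:irregular}]
Suppose that $(x,\Lambda)$ fails to be regular at the prime $p$ and the line $l$. Since $p\nmid p_D$, we have $l\ne[x]$, so $l=[x^*+\lambda x]$ for some $\lambda$ modulo $p$. A vector $y$ with $[y]=l$ and $\det(x,y)=\pm p_D$ lies in $\pm p_D(x^*+\lambda x)+p\bZ x$. Projecting on $x$ gives
\begin{equation}\label{eq:hit}
\Big\|\frac{p_D(\xi(x)+\lambda)}p\Big\|_{\bR/\bZ}\le\frac{C_0}P.
\end{equation}
More than $4^J$ sets $D$ satisfy \eqref{eq:hit}. So we can choose three of them whose complements $a_i=\Lambda\setminus D_i$ satisfy $a_2\not\subset a_1$ and $a_3\not\subset a_1\cup a_2$.

A multiple of a Fej\'er kernel gives a trigonometric polynomial $\mathcal F\ge0$ of degree at most $P$, with coefficients $O(1/P)$, which is at least $1$ within $C_0/P$ of the integers. The indicator of irregularity is at most
$$\sum_{p\in\cP\setminus\Lambda}\ \sum_{D_1,D_2,D_3}\ \sum_{\lambda\bmod p}\ \prod_{i=1}^3\mathcal F\Big(\frac{p_{D_i}(\xi(x)+\lambda)}p\Big),$$
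where the triples are of the kind just described. This is a trigonometric polynomial in $\xi(x)$ with integer frequencies. Its degree and the sum of the absolute values of its coefficients are $X^{o(1)}$.

If $\sum h_ip_{D_i}=0$ with $|h_i|\le P$, then a prime of $a_3\setminus(a_1\cup a_2)$ divides $h_3$, so $h_3=0$. Likewise $h_2=0$, and then $h_1=0$. The constant term is therefore $\ll|\cP|\binom nJ^3P^{-2}\lle1/P$.

Now sum over all primitive $x\in\pi_\Lambda\cO$ in a box of side $O(\sqrt{Xp_\Lambda})$; there are $O(X)$ of them. The constant term gives $O(XP^{-1/2})$, and by Lemma \ref{lem:Weyl} the other terms give $X^{3/4+o(1)}$.
\end{proof}

\end{document}
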